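\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}
\title[A short proof of unconditional well-posedness for mKdV]{A short proof of unconditional well-posedness for the periodic modified Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Molinet, Pilod and Vento that the modified Korteweg-de Vries equation is unconditionally well-posed in $H^s(\T)$ for $s\ge1/3$. The argument covers both signs, all times and all $s\ge 1/6$. To each weak solution bounded in $L^3(\T)$ we attach an entire matrix function, and the Phragm\'en-Lindel\"of principle shows that this function is determined by the initial datum.
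\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the modified Korteweg-de Vries (mKdV) equation
\begin{equation}\label{mKdV}
\partial_tu+\partial_x^3u-\sigma\partial_x(u^3)=0,\qquad u(0,\cdot)=u_0,
\end{equation}
with $\sigma=\pm1$, $x\in\T=\R/\Z$ and $u$ real-valued.

Local well-posedness in $H^s(\T)$ was obtained by Bourgain \cite{Bo} for $s\ge1/2$, by Takaoka and Tsutsumi \cite{TT} for $s>3/8$, and by Nakanishi, Takaoka and Tsutsumi \cite{NTT} for $s>1/3$. In these works uniqueness holds in an auxiliary space. Using complete integrability, Kappeler and Topalov \cite{KT} extended the smooth defocusing flow continuously to $L^2(\T)$, and Forlano \cite{Fo} treated both signs by the commuting flows of Killip and Vi\c{s}an \cite{KV}. Such an extension singles out the limits of smooth solutions, but does not exclude other weak solutions.

Uniqueness in the whole of $L^\infty(0,T;H^s)$ is called \emph{unconditional}, after Kato \cite{Ka}. Kwon and Oh \cite{KO} established it for \eqref{mKdV} when $s\ge1/2$. Molinet, Pilod and Vento \cite{MPV} then proved unconditional well-posedness for $s\ge1/3$. Their proof combines Bourgain spaces, refined Strichartz estimates, a smoothing effect derived from a modified energy of degree six, and a second modified energy for the difference of two solutions. We know of no other proof on the circle below $s=1/2$. The recent uniqueness theorem of Ouyang \cite{Ou} deals with Green solutions of the defocusing equation on the line.

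Here we prove the theorem of \cite{MPV} without these tools. The proof reaches $s=1/6$, the lowest index for which $H^s(\T)\subset L^3(\T)$, and so the lowest for which the cubic term is always integrable. In contrast with \cite{MPV}, it relies on the Lax pair, and it does not apply to non-integrable perturbations of \eqref{mKdV}.

The idea is as follows. The time part of the Lax pair, integrated along $x=0$, gives a matrix $\Gamma(z)$ which is entire and of order at most three in the spectral parameter $z$. It maps a Floquet vector at time $0$ to $e^{\theta(z)}$ times the Floquet vector at time $t$. Up to an error that vanishes at infinity along non-vertical rays, $\theta(z)$ involves only conserved quantities. Hence, for two solutions with the same datum, $\Gamma\widetilde\Gamma^{-1}$ tends to the identity along these rays. It is therefore equal to the identity, and the solutions coincide.

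The closest earlier argument is that of Zhang \cite[Lemma 12]{Zh}, who compares time transfer matrices in this way for classical solutions of the defocusing NLS hierarchy with bounded derivatives; see also \cite{KWXZ}. A similar use of the Phragm\'en-Lindel\"of principle occurs in Bennewitz's proof of the Borg-Marchenko theorem \cite{Be}, and the evolution of Weyl functions by the time transfer matrix was studied by Sakhnovich \cite{Sa}. Our contribution is to make the argument work in $L^3$, where the Lax pair, which contains $u_x$ and $u_{xx}$, cannot be restricted to $x=0$. We regularize the solution, absorb the regularization error into the Lax pair, and control both $\Gamma$ and $\theta$ by averaging in $x$.

Once uniqueness is known, existence and continuous dependence follow by compactness, and the bounds needed for this come from known ideas. For $s<1/2$ we integrate a conserved quantity over the spectral parameter, following Killip, Vi\c{s}an and Zhang \cite{KVZ}. For $s\ge1/2$ we use one quartic correction of the type introduced in \cite{CKSTT}. Both arguments are given in full.

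\section{Notation, classical tools and statement of the result}

Together with \eqref{mKdV} we treat the renormalized equation
\begin{equation}\label{remKdV}
\partial_tu+\partial_x^3u-\sigma\partial_x\bigl(u^3-3P_0(u^2)u\bigr)=0,\qquad u(0,\cdot)=u_0,
\end{equation}
where $P_0g=\int_\T g\,dx$. It is reduced to \eqref{mKdV} in Subsection \ref{back}. Set $F(u)=u^3$ for \eqref{mKdV} and $F(u)=u^3-3P_0(u^2)u$ for \eqref{remKdV}.

\begin{definition}
Let $T>0$ and $u_0\in L^3(\T)$. A real-valued $u\in L^\infty(0,T;L^3(\T))$ is a \emph{solution} with datum $u_0$ if, for all $\phi\in C_c^\infty(]-T,T[\times\T)$,
\[
\int_0^T\!\!\int_\T\bigl[(\phi_t+\phi_{xxx})u-\sigma\phi_xF(u)\bigr]\,dx\,dt+\int_\T\phi(0,\cdot)u_0\,dx=0 .
\]
\end{definition}

\begin{remark}\label{rep}
Write $\widehat g(\xi)=\int_\T e^{-i\xi x}g\,dx$ for $\xi\in2\pi\Z$. After a change of $u$ on a null set of times, the definition says that each $\widehat u(\cdot,\xi)$ is Lipschitz on $[0,T]$ and
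\begin{equation}\label{ode}
\partial_t\widehat u(t,\xi)=i\xi^3\widehat u(t,\xi)+i\sigma\xi\,\widehat{F(u)}(t,\xi),\qquad \widehat u(0,\xi)=\widehat u_0(\xi).
\end{equation}
We always use this representative. It is weakly continuous in $L^3$, so that $\|u(t)\|_{L^3}$ is bounded by $\|u\|_{L^\infty(0,T;L^3)}$ for every $t\in[0,T]$.
\end{remark}

\begin{definition}
Let $s\ge1/6$. The equation is \emph{unconditionally globally well-posed} in $H^s(\T)$ if the following holds for every $T>0$. Each $u_0\in H^s(\T)$ gives rise to a solution $u\in C([0,T];H^s)$, there is no other solution with this datum in $L^\infty(0,T;H^s)$, and $u_0\mapsto u$ is continuous from $H^s$ to $C([0,T];H^s)$.
\end{definition}

The local notion in \cite{MPV} asks for the same properties on balls of $H^s$, with $T$ depending on the radius. The main theorem of \cite{MPV} is thus contained in the following one.

\begin{theorem}\label{main}
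For both signs and all $s\ge1/6$, equations \eqref{mKdV} and \eqref{remKdV} are unconditionally globally well-posed in $H^s(\T)$. Moreover, each of them has at most one solution in $L^\infty(0,T;L^3(\T))$ with a given datum.
\end{theorem}

\subsection{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, $\int g$ for $\int_\T g\,dx$, and $L^p_TX$ for $L^p(0,T;X)$. Sums over frequencies run over $2\pi\Z$. The inequality $A\lesssim B$ means that $A$ is at most a constant times $B$. Matrices carry the operator norm $|\cdot|$, and $e_1,e_2$ is the standard basis of $\C^2$. We set
\[
S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
To treat both signs at once, fix $c\in\C$ with $c^2=\sigma/2$. If $u$ solves \eqref{mKdV}, then $q=cu$ solves
\begin{equation}\label{eqq}
q_t+q_{xxx}=2(q^3)_x .
\end{equation}

\subsection{Classical tools}
Besides the embeddings $H^{1/6}(\T)\subset L^3(\T)$ and $H^{1/3}(\T)\subset L^6(\T)$ and textbook analysis, we use two facts.
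\begin{itemize}
\item Every real $u_0\in C^\infty(\T)$ gives rise to a global smooth solution of \eqref{mKdV}. This is the classical consequence of the energy method and the polynomial conservation laws; see also \cite{Bo}.
\item (Phragm\'en-Lindel\"of, \cite[Ch.~VI, \S4]{Co}.) If an entire function is $O(e^{A|z|^3})$ for some $A$ and is bounded on the two sides of a sector of opening less than $\pi/3$, then it is bounded in that sector.
\end{itemize}

\section{A priori estimates on solutions}

\subsection{Preliminaries}
Let $z\in\C$ with $a:=|\re z|\ge1$. The inverse of $2z+\partial_x$ on $\T$ is
\[
G_zg(x)=\pm\int_0^\infty e^{\mp2zy}g(x\mp y)\,dy,\qquad \pm=\operatorname{sign}(\re z).
\]
Plancherel's identity, and H\"older's inequality on each period, give
\begin{equation}\label{G}
\|G_zg\|_2\le a^{-1}\|g\|_2,\qquad \|G_zg\|_\infty\le2a^{\frac1p-1}\|g\|_p\quad(1\le p\le\infty).
\end{equation}

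\begin{lemma}\label{ric}
Let $q\in L^2(\T;\C)$ and $a=|\re z|\ge R(q):=64(1+\|q\|_2^2)$. There is a unique $r=r[q,z]\in C(\T)$ such that $\|r\|_\infty\le1/2$ and
\begin{equation}\label{riccati}
r_x+2zr=q(1-r^2).
\end{equation}
The map $q\mapsto r$ is $C^1$ from $L^2$ to $C(\T)$ and commutes with translations, and
\begin{equation}\label{rbound}
\|r\|_\infty\le3a^{\frac1p-1}\|q\|_p\qquad(p=2,3).
\end{equation}
\end{lemma}

\begin{proof}
Since $2a^{-1/2}\|q\|_2\le1/4$, it follows from \eqref{G} that $r\mapsto G_z(q(1-r^2))$ maps the ball $\|r\|_\infty\le1/2$ into its interior, with Lipschitz constant $1/4$. The fixed point satisfies \eqref{rbound} by \eqref{G}, and is $C^1$ in $q$ by the implicit function theorem.
\end{proof}

We define $\alpha(q,z)=\int q\,r[q,z]$. Let $q=cu$ with $u$ real, and let $z=\kappa\ge R(q)$ be real. Then $\alpha=\int qG_\kappa q-\int qG_\kappa(qr^2)$, and the last integral is at most $\kappa^{-1}\|q\|_2^2\|r\|_\infty^2\lesssim\kappa^{-2}\|u\|_2^4$ in modulus. Computing the first one by Plancherel's identity, we get
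\begin{equation}\label{alpha}
4\sigma\kappa\,\alpha(q,\kappa)=\sum_\xi\frac{4\kappa^2}{4\kappa^2+\xi^2}|\widehat u(\xi)|^2+O\bigl(\kappa^{-1}\|u\|_2^4\bigr)
\end{equation}
with an absolute constant.

\subsection{Conservation laws for weak solutions}\label{cons}
Let $u\in L^\infty_TL^3$ solve \eqref{mKdV}, and put $q=cu$, $q_0=cu_0$ and $R=\sup_tR(q(t))$. Let $\mathcal F_n$ denote convolution in $x$ with the Fej\'er kernel, and set
\[
q_n=\mathcal F_nq,\qquad f_n=2\mathcal F_n(q^3)-2q_n^3 .
\]
By \eqref{eqq},
\begin{equation}\label{forced}
\partial_tq_n+\partial_x^3q_n=\partial_x(2q_n^3+f_n).
\end{equation}
For every $t$ we have $\|q_n(t)\|_p\le\|q(t)\|_p$ for $p=2,3$ and $\|f_n(t)\|_1\le4\|q(t)\|_3^3$. Also $q_n(t)\to q(t)$ in $L^3$ and $f_n(t)\to0$ in $L^1$. By dominated convergence,
\begin{equation}\label{fsmall}
f_n\to0\quad\text{in }L^1_TL^1 .
\end{equation}
Both $q_n$ and $f_n$ take values in a finite-dimensional space of trigonometric polynomials; $q_n$ is Lipschitz in $t$ and $f_n$ is bounded. So the differential identities below hold classically for all $x$ and almost all $t$, and may be integrated in $t$.

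We use the Lax pair of \cite{AKNS}, with $f_n$ added to its time part:
\begin{equation}\label{UV}
U_n=\begin{pmatrix}z&q_n\\q_n&-z\end{pmatrix},\qquad
V_n=(2q_n^2-4z^2)U_n+(f_n-\partial_x^2q_n)S-2z(\partial_xq_n)J .
\end{equation}
From $[U_n,S]=2zJ$, $[U_n,J]=2zS-2q_n\diag(1,-1)$ and \eqref{forced}, we find
\begin{equation}\label{curv}
\partial_tU_n-\partial_xV_n+[U_n,V_n]=2zf_nJ .
\end{equation}
The purpose of adding $f_n$ to $V_n$ is that no derivative of $f_n$ remains in \eqref{curv}.

For $|\re z|\ge R$, let $r_n=r[q_n(t),z]$ and $v_n=(1,r_n)^{\mathsf T}$. Define scalar periodic functions $\beta_n$ and $\rho_n$ by
\begin{equation}\label{vt}
\partial_tv_n=(V_n-\beta_n)v_n+\rho_ne_2 .
\end{equation}
The first component of this equation reads
\begin{equation}\label{beta}
\beta_n=(2q_n^2-4z^2)(z+q_nr_n)+(f_n-\partial_x^2q_n-2z\partial_xq_n)r_n .
\end{equation}

\begin{lemma}\label{local}
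Fix $z$ with $|\re z|\ge R$. As $n\to\infty$,
\[
\rho_n\to0\ \text{ in }L^1_TL^\infty,\qquad \varepsilon_n:=\partial_t(q_nr_n)-\partial_x\beta_n\to0\ \text{ in }L^1_TL^1 .
\]
\end{lemma}

\begin{proof}
We omit the index $n$. Equation \eqref{riccati} says that $v_x=(U-z-qr)v$. Differentiate this in $t$, differentiate \eqref{vt} in $x$, and subtract. By \eqref{curv},
\[
2zfJv-\varepsilon v+\rho(U-z-qr)e_2-\rho_xe_2=0 .
\]
The two components of this identity give
\[
\varepsilon=2zfr+q\rho,\qquad \rho_x+2z\rho=-2qr\rho-2zf(1+r^2).
\]
Apply $G_z$ to the second equation and use \eqref{G} with $p=2$ and $p=1$. This yields $\|\rho\|_\infty\le\frac14\|\rho\|_\infty+5|z|\|f\|_1$. Both claims now follow from \eqref{fsmall}.
\end{proof}

\begin{proposition}\label{conserved}
For all $t\in[0,T]$ and $|\re z|\ge R$,
\[
\alpha(q(t),z)=\alpha(q_0,z)\qquad\text{and}\qquad\|u(t)\|_2=\|u_0\|_2 .
\]
\end{proposition}

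\begin{proof}
We have $\alpha(q_n(t),z)-\alpha(q_n(0),z)=\int_0^t\int\varepsilon_n\to0$, and $\alpha$ is continuous on $L^2$. This proves the first identity. For the second, let $\kappa\to\infty$ in \eqref{alpha}.
\end{proof}

\subsection{Uniform estimates on smooth solutions}

\begin{proposition}\label{tails}
Let $s,T>0$, and let $\mathcal K\subset C^\infty(\T;\R)$ be relatively compact in $H^s$. The smooth solutions of \eqref{mKdV} with data in $\mathcal K$ are bounded in $L^\infty_TH^s$, and
\[
\lim_{K\to\infty}\ \sup_{u_0\in\mathcal K}\ \sup_{0\le t\le T}\ \sum_{|\xi|\ge K}|\xi|^{2s}|\widehat u(t,\xi)|^2=0 .
\]
\end{proposition}

\begin{proof}
Constants may depend on $s$, $T$ and $\mathcal K$. We shall choose even weights $w_K$ with
\[
0\le w_K(\xi)\lesssim|\xi|^{2s},\qquad w_K(\xi)\gtrsim|\xi|^{2s}\ \text{ for }|\xi|\ge K,\qquad\lim_{K\to\infty}w_K(\xi)=0,
\]
such that $E_K(u)=\sum_\xi w_K(\xi)|\widehat u(\xi)|^2$ satisfies, for some $\nu>0$ and all large $K$,
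\begin{equation}\label{EK}
|E_K(u(t))-E_K(u_0)|\lesssim K^{-\nu}\bigl(1+\|u\|_{L^\infty_TH^s}^2\bigr),\qquad 0\le t\le T .
\end{equation}
This is enough. Indeed, $\|u(t)\|_{H^s}^2\lesssim K^{2s}\|u_0\|_2^2+E_K(u(t))$, so \eqref{EK} with one large $K$ gives the $H^s$ bound. The limit then follows from \eqref{EK}, because $E_K\to0$ uniformly on compact subsets of $H^s$.

\smallskip
\noindent\textbf{Case 1: $s<1/2$.} By Proposition \ref{conserved} and \eqref{alpha}, for $\kappa\ge R(cu_0)$,
\[
\Bigl|\sum_\xi\frac{\xi^2}{4\kappa^2+\xi^2}\bigl(|\widehat u(t,\xi)|^2-|\widehat u_0(\xi)|^2\bigr)\Bigr|\lesssim\kappa^{-1}.
\]
Integrating against $\kappa^{2s-1}d\kappa$ gives \eqref{EK} with $\nu=1-2s$ and
\[
w_K(\xi)=\int_K^\infty\frac{\xi^2\,\kappa^{2s-1}}{4\kappa^2+\xi^2}\,d\kappa .
\]
The upper bound on $w_K$ follows by extending the integral to $]0,\infty[$, and the lower bound by restricting it to $[|\xi|,2|\xi|]$.

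\smallskip
\noindent\textbf{Case 2: $s\ge1/2$.} By Case 1, the solutions are bounded in $L^\infty_TH^{1/3}$. Take $w_K(\xi)=|\xi|^{2s}\chi(\xi/K)$, where $\chi\ge0$ is smooth and even, vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $]-1,1[$. Put $g(\xi)=\xi w_K(\xi)$. On the set $\xi_1+\dots+\xi_4=0$, define
\[
\mu=\frac{g(\xi_1)+\dots+g(\xi_4)}{\xi_1^3+\dots+\xi_4^3},\qquad \Lambda(u)=\sum_{\xi_1+\dots+\xi_4=0}\mu\prod_{j=1}^4\widehat u(\xi_j).
\]
The denominator equals $-3(\xi_1+\xi_2)(\xi_1+\xi_3)(\xi_2+\xi_3)$. Where it vanishes, so does the numerator, since $g$ is odd, and we set $\mu=0$ there. By \eqref{ode} and symmetrization, $\frac{d}{dt}E_K=-\frac{i\sigma}2\sum(g(\xi_1)+\dots+g(\xi_4))\prod_j\widehat u(\xi_j)$. This cancels the quartic part of $\frac\sigma2\frac d{dt}\Lambda$, so that
\begin{equation}\label{modif}
\frac d{dt}\Bigl(E_K(u)+\frac\sigma2\Lambda(u)\Bigr)=2i\sum_{\xi_1+\dots+\xi_4=0}\mu\,\xi_4\,\widehat u(\xi_1)\widehat u(\xi_2)\widehat u(\xi_3)\widehat{u^3}(\xi_4).
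\end{equation}

To bound $\mu$, let $b_1,b_2,b_3$ be the halves of $\xi_1+\xi_2$, $\xi_1+\xi_3$, $\xi_2+\xi_3$. The eight numbers $\pm b_1\pm b_2\pm b_3$ are the $\pm\xi_j$. Hence $N:=\max_j|\xi_j|=|b_1|+|b_2|+|b_3|$, and
\[
\int_{-b_1}^{b_1}\int_{-b_2}^{b_2}\int_{-b_3}^{b_3}g'''(y_1+y_2+y_3)\,dy=-2\sum_{j=1}^4g(\xi_j).
\]
Thus, when $b_1b_2b_3\ne0$, $6\mu$ is the mean of $g'''(y_1+y_2+y_3)$ over this box. Integrating first along its longest side, we get $|\mu|\lesssim N^{-1}\sup_{|y|\le N}|g''(y)|$. Since $s\ge1/2$,
\[
(1+|\xi_4|)|\mu|\lesssim N^{2s-1}\mathbf 1_{N\ge K/2}\lesssim K^{-1/3}N^{2(s-1/3)} .
\]
Now expand $\widehat{u^3}$ in \eqref{modif}. In the resulting sum, as in $\Lambda$, the frequencies add up to zero, so the two largest are $\gtrsim N$. Define $h$ by $\widehat h=|\widehat u|$. By H\"older's inequality, $\Lambda(u)$ and the right side of \eqref{modif} are bounded by a constant times
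\[
K^{-1/3}\bigl\||\partial_x|^{s-1/3}h\bigr\|_6^2\bigl(\|h\|_6^2+\|h\|_6^4\bigr)\lesssim K^{-1/3}\|u\|_{H^s}^2 ,
\]
where we used $H^{1/3}\subset L^6$. Integrating \eqref{modif} in time gives \eqref{EK} with $\nu=1/3$.
\end{proof}

\section{Estimates for the transfer matrix}

We return to the weak solution of Subsection \ref{cons}. In this section constants may depend on $T$ and $\|q\|_{L^\infty_TL^3}$, but not on $n$, $t$ or $z$. For $z\in\C$, define $\Gamma_n(t,z)$ by
\begin{equation}\label{Gamma}
\partial_t\Gamma_n=V_n|_{x=0}\,\Gamma_n,\qquad\Gamma_n(0,z)=I .
\end{equation}
The matrix $V_n$ is traceless and polynomial in $z$, and $SV_n(z)S=V_n(-z)$. Hence $\Gamma_n$ is entire in $z$, $\det\Gamma_n=1$ and $S\Gamma_n(t,z)S=\Gamma_n(t,-z)$. In particular $|\Gamma_n^{-1}|=|\Gamma_n|$. We have no uniform bound on the coefficient in \eqref{Gamma}, but we do have one on the solution.

\begin{lemma}\label{growth}
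There is a constant $A$ such that $|\Gamma_n(t,z)|\le2e^{A(1+|z|)^3}$ for all $n$, $t\in[0,T]$ and $z\in\C$.
\end{lemma}

\begin{proof}
We omit the index $n$ and put $\lambda=1+|z|$. Let $\Psi(t,x)$ solve $\Psi_x=U\Psi$ with $\Psi(t,0)=\Gamma(t)$. Take $\delta=c_0/\lambda$, with $c_0\in\,]0,1[$ a constant so small that
\[
\int_0^\delta|U|\,dx\le\delta|z|+\delta^{1/2}\|q\|_2\le\frac14 .
\]
By Gronwall's lemma, $|\Psi-\Gamma|\le\frac13|\Gamma|$ for $0\le x\le\delta$. Choose $0\le\varphi\in C_c^\infty(]0,\delta[)$ with integral $1$ and $|\varphi^{(j)}|\lesssim\delta^{-1-j}$ for $j\le3$. Then $Y(t)=\int_0^\delta\varphi\Psi\,dx$ satisfies
\begin{equation}\label{Y}
\tfrac23|\Gamma|\le|Y|\le\tfrac43|\Gamma| .
\end{equation}

To estimate $Y'$, write $\Psi_t=V\Psi+\eta$. By \eqref{Gamma} and \eqref{curv}, $\eta(t,0)=0$ and $\eta_x=U\eta+2zfJ\Psi$. So $|\eta|\lesssim\lambda|\Gamma|$ on $[0,\delta]$. Next, since $U^2=(z^2+q^2)I$,
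\[
\Psi_{xxx}=\bigl(q_{xx}S+3qq_xI-zq_xJ+(z^2+q^2)U\bigr)\Psi .
\]
With $W=\frac32q^2I-3zqJ$, comparison with \eqref{UV} gives
\[
V\Psi=-\Psi_{xxx}+(W\Psi)_x+\bigl(3(q^2-z^2)U-WU+fS\bigr)\Psi .
\]
After integration by parts against $\varphi$, no derivative of $q$ is left, and
\[
|Y'|\lesssim|\Gamma|\int_0^\delta\Bigl(|\varphi'''|+|\varphi'|\bigl(|q|^2+\lambda|q|\bigr)+\varphi\bigl(\lambda^3+|q|^3+|f|\bigr)\Bigr)dx\lesssim\lambda^3|Y| .
\]
We conclude by Gronwall's lemma and \eqref{Y}.
\end{proof}

For $|\re z|\ge R$, let $v(t,z)=\bigl(1,\,r[q(t),z](0)\bigr)^{\mathsf T}$ and
\[
\omega(z)=-4z^3+6z\int q_0^2-12z^2\alpha(q_0,z).
\]
Note that $v(0,z)$ and $\omega(z)$ depend only on the initial datum.

\begin{proposition}\label{transfer}
Fix $t\in[0,T]$. There is an entire matrix function $\Gamma$ with
\begin{equation}\label{props}
\det\Gamma=1,\qquad S\Gamma(z)S=\Gamma(-z),\qquad|\Gamma(z)|\le2e^{A(1+|z|)^3},
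\end{equation}
such that, for $a=|\re z|\ge R$,
\begin{equation}\label{floquet}
\Gamma(z)v(0,z)=e^{\theta(z)}v(t,z),\qquad\text{where}\quad|\theta(z)-t\omega(z)|\lesssim a^{-2/3}+|z|a^{-4/3}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{growth} and Montel's theorem, a subsequence of $\Gamma_n(t,\cdot)$ converges locally uniformly to a function $\Gamma$ satisfying \eqref{props}. Fix $z$ with $a\ge R$ and set $\theta_n(\tau)=\int_0^\tau\beta_n(\tau',0)\,d\tau'$. By \eqref{vt} and \eqref{Gamma}, on the line $x=0$,
\begin{equation}\label{transport}
\partial_\tau\bigl(e^{\theta_n}\Gamma_n^{-1}v_n\bigr)=e^{\theta_n}\rho_n\Gamma_n^{-1}e_2 .
\end{equation}

We compute $\theta_n$ by averaging in $x$. Since $\beta_n(\tau,0)=\int\beta_n-\int_0^1(1-x)\partial_x\beta_n\,dx$, Lemma \ref{local} gives
\begin{equation}\label{thetan}
\theta_n(\tau)=\int_0^\tau\!\!\int\beta_n-\Bigl[\int_0^1(1-x)q_nr_n\,dx\Bigr]_0^\tau+o(1)
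\end{equation}
as $n\to\infty$, uniformly in $\tau\in[0,T]$. The derivatives of $q_n$ in \eqref{beta} can be removed from $\int\beta_n$ by using \eqref{riccati} twice. Omitting the index $n$,
\begin{align*}
-\int(q_{xx}+2zq_x)r&=\int q_x(r_x-2zr)=\int q_x(q-4zr-qr^2)\\
&=\int(4zq+q^2r)r_x=\int(4zq+q^2r)(q-2zr-qr^2).
\end{align*}
Therefore
\[
\int\beta_n=-4z^3+6z\int q_n^2-12z^2\alpha(q_n,z)+\int\bigl(3q_n^3r_n-q_n^3r_n^3-6zq_n^2r_n^2+f_nr_n\bigr).
\]
In particular, for our fixed $z$, the $\theta_n$ are bounded uniformly in $n$ and $\tau$.

At each time, $q_n\to q$ in $L^3$, and $r_n\to r:=r[q,z]$ uniformly in $x$. By \eqref{thetan}, dominated convergence and Proposition \ref{conserved}, $\theta_n(t)$ tends to
\[
\theta(z)=t\omega(z)+\int_0^t\!\!\int\bigl(3q^3r-q^3r^3-6zq^2r^2\bigr)-\Bigl[\int_0^1(1-x)qr\,dx\Bigr]_0^t .
\]
The bound in \eqref{floquet} follows, because $\|r\|_\infty\lesssim a^{-2/3}$ by \eqref{rbound}. Finally, the right side of \eqref{transport} tends to zero in $L^1(0,T)$ by Lemmas \ref{local} and \ref{growth}. Integrating over $[0,t]$ and passing to the limit along the subsequence, we obtain $e^{\theta(z)}\Gamma(z)^{-1}v(t,z)=v(0,z)$.
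\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Unconditional uniqueness for the mKdV equation}\label{uniq}
Let $u,\widetilde u\in L^\infty_TL^3$ be solutions of \eqref{mKdV} with the same datum. Objects attached to $\widetilde u$ carry a tilde. Fix $t\in[0,T]$, apply Proposition \ref{transfer} to both solutions, and set
\[
Q(z)=\Gamma(z)\widetilde\Gamma(z)^{-1},\qquad d(z)=\theta(z)-\widetilde\theta(z).
\]
By \eqref{props}, $Q$ is entire, $Q(z)=O(e^{A'|z|^3})$ for some $A'$, and $Q(z)S=SQ(-z)$. The two solutions share $v(0,z)$, so for $|\re z|\ge\max(R,\widetilde R)$ we have
\begin{equation}\label{Q}
Q(z)\,\widetilde v(t,z)=e^{d(z)}v(t,z),\qquad Q(z)\,S\widetilde v(t,-z)=e^{d(-z)}Sv(t,-z).
\end{equation}
They also share $\omega$. Hence $d(\pm z)\to0$ as $z\to\infty$ along any non-vertical ray, by \eqref{floquet}. Along such a ray $v(t,\pm z)$ and $\widetilde v(t,\pm z)$ tend to $e_1$, by \eqref{rbound}. Since $Se_1=e_2$, \eqref{Q} shows that $Q(z)\to I$.

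The seven rays $\arg z=2\pi k/7$ are non-vertical, and they divide $\C$ into sectors of opening less than $\pi/3$. By the Phragm\'en-Lindel\"of principle, $Q$ is bounded, and by Liouville's theorem, $Q\equiv I$.

Fix $z\ge\max(R,\widetilde R)$. The vectors $v(t,z)$ and $\widetilde v(t,z)$ are proportional by \eqref{Q}, and both have first component $1$. So $r[q(t),z]$ and $r[\widetilde q(t),z]$ agree at $x=0$. Applying this to all spatial translates of $u$ and $\widetilde u$, we see that they agree on $\T$. Call this common function $r$. Then \eqref{riccati} gives
\[
q(t)=\frac{r_x+2zr}{1-r^2}=\widetilde q(t).
\]
This proves uniqueness in $L^\infty_TL^3$, and hence in $L^\infty_TH^s$ for $s\ge1/6$.

\subsection{Existence and continuous dependence}
Let $s\ge1/6$, $T>0$ and $u_0\in H^s$. Take any sequence of smooth real data $u_{0,n}\to u_0$ in $H^s$, and let $u_n$ be the corresponding smooth solutions. By Proposition \ref{tails}, they are bounded in $C([0,T];H^s)$ and their high frequencies are uniformly small in this space. As $H^s\subset L^3$, \eqref{ode} shows that, for each $\xi$, the functions $\widehat u_n(\cdot,\xi)$ are uniformly Lipschitz. By the Arzel\`a-Ascoli theorem, $(u_n)$ is relatively compact in $C([0,T];H^s)$.

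Convergence in this space implies convergence of the cubes in $C([0,T];L^1)$. So every limit point solves \eqref{mKdV} with datum $u_0$. By Subsection \ref{uniq} there is only one limit point $u$, and the whole sequence converges to it. This proves existence.

Now let $u_0^m\to u_0$ in $H^s$, with solutions $u^m$. By what we have just proved, there are smooth solutions $\widetilde u^m$ with $\|\widetilde u^m-u^m\|_{C([0,T];H^s)}\le1/m$. Their data converge to $u_0$ in $H^s$, so $\widetilde u^m\to u$ in $C([0,T];H^s)$. Hence $u^m\to u$ in the same space.

\subsection{Back to the renormalized equation}\label{back}
For $u\in L^\infty_TL^3$, put
\[
u^\sharp(t,x)=u(t,x-y(t)),\qquad y(t)=3\sigma\int_0^t\|u(\tau)\|_2^2\,d\tau .
\]
Translations preserve the $L^2$ norm, so $u\mapsto u^\sharp$ is a bijection of $L^\infty_TL^3$. It multiplies $\widehat u(t,\xi)$ by the Lipschitz function $e^{-i\xi y(t)}$. By \eqref{ode}, $u$ solves \eqref{mKdV} if and only if $u^\sharp$ solves \eqref{remKdV} with the same datum. This gives uniqueness for \eqref{remKdV}.

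The action of translations is jointly continuous on $\R\times H^s$, and $y\in C([0,T])$ depends continuously on $u\in C([0,T];H^s)$. So $u\mapsto u^\sharp$ maps $C([0,T];H^s)$ continuously into itself. Existence and continuous dependence for \eqref{remKdV} follow, and Theorem \ref{main} is proved.\qed

\end{document}
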